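\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Langlands duality for every Hitchin fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the degree zero line bundles on any fibre of the Hitchin fibration of a semisimple group, however singular or non-reduced, are parametrized by regular Higgs bundles for the Langlands dual group. We calculate their cohomology and deduce that the Fourier--Mukai transform from the stable regular locus is fully faithful over the whole base. (In genus two, factors of type $A_1$ are excluded.) For $G_2$ this extends Hitchin's duality between the fibres over $(f,q)$ and $(f,f^3/54-q)$ to all $f$ and $q$.
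\end{abstract}

\section{Introduction}

In the account of the geometric Langlands programme given by Kapustin and Witten \cite{KW}, the Hitchin fibrations of a group $G$ and of its Langlands dual $\check G$ are mirror to each other. The first mathematical sign of this is that their generic fibres are dual abelian varieties. Hausel and Thaddeus \cite{HT} showed this for $SL(n)$, Donagi and Pantev \cite{DP} proved it in general, and Chen and Zhu \cite{CZ} gave an algebraic proof. Hitchin \cite{H} used spectral curves to treat $Sp(2m)$, $SO(2m+1)$ and $G_2$. For $G_2$ a point of the base is a pair $(f,q)$ of differentials of degrees $2$ and $6$, and he found that the dual of a generic fibre lies over
$$(f,q^{\vee})=(f,\frac{1}{54}f^3-q).$$

The dual of an abelian variety is its group of degree zero line bundles, and this group makes sense for a singular fibre too. There is a natural candidate for it. Call a Higgs bundle \emph{regular} if the Higgs field is everywhere a regular element of the Lie algebra. The regular $\check G$-Higgs bundles over a point $b$ of the base form a commutative group $\check P_b$, which for generic $b$ is the whole fibre.

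Several cases are known. For $GL(n)$, Arinkin \cite{A1}, \cite{A2} dealt with integral spectral curves, and Melo, Rapagnetta and Viviani \cite{MRV} with fine compactified Jacobians of reduced ones. They obtain equivalences of derived categories. Toda \cite{T1}, \cite{T2} has recently done so for moduli stacks in type $A$, over certain loci of reduced curves. For other groups, Arinkin and Fedorov \cite{AF} constructed a fully faithful Fourier--Mukai transform for integrable systems with integral fibres, and Horn \cite{Ho} compared a class of singular fibres for $Sp(2m)$ and $SO(2m+1)$. The work closest to ours is that of M.~Li \cite{Li}. He constructed a Poincar\'e line bundle on singular fibres for general $G$, and proved duality and full faithfulness where the cameral curve is integral. The cohomology of the trivial line bundle on the stack of Higgs bundles was found by Frenkel and Teleman \cite{FT}.

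Here we remove every condition on $b$. The cameral curve may be reducible or non-reduced, and the nilpotent cone is included. If $M_b$ is the fibre of a component of the moduli space of semistable $G$-Higgs bundles, we prove that
$$\Pic^0(M_b)\cong(\check P_b)^0\qquad\mbox{for all } b.$$
The other components of finite order in $\check P_b$ account for the remaining degree zero line bundles on the moduli stack. We also prove that every non-zero element of $\check P_b$ defines a line bundle without cohomology on the stack of all Higgs bundles over $b$, and that the Fourier--Mukai transform from the stable regular $\check G$-Higgs bundles is fully faithful. The precise statement is Theorem \ref{main}.

On an abelian variety the vanishing of cohomology is proved using translations \cite{Mu}. On a singular fibre the translations no longer act transitively, and we use instead a Hecke correspondence which depends on a point of the cameral curve. It shows that only elements of finite order can give cohomology. A calculation of weights transfers this to the semistable locus, and an argument of Arinkin \cite{A1} about supports then completes the proof.

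The strongest statement one could hope for is an equivalence of categories over the whole base, conjectured in \cite{DP} and made precise by P\u adurariu and Toda \cite{PT}. We do not prove this. It would require a Poincar\'e sheaf at pairs of Higgs bundles neither of which is regular.

\section{The Hitchin fibration}
\subsection{Higgs bundles}\label{higgs}

Let $\Sigma$ be a compact Riemann surface of genus $g>1$ with canonical bundle $K$, and $G$ a connected complex semisimple group. \emph{If $g=2$ we assume throughout that $G$ has no simple factor of type $A_1$.} Let $T$ be a maximal torus, $W$ the Weyl group and $\lie c=\lie t/W$. Choose basic invariant polynomials for the simple factors, of degrees $d_i$. Twisting $\lie c$ by $K$ gives the vector bundle $\lie c_K=\bigoplus K^{d_i}$, and the base
$$B=H^0(\Sigma,\lie c_K)$$
has dimension $n=(g-1)\dim G$.

Let $\HH$ be the stack of all $G$-Higgs bundles $(E,\Phi)$. It is a local complete intersection of the expected dimension $2n$. Its connected components $\HH^\gamma$ are indexed by $\gamma\in\pi_1(G)$, and the Hitchin map $h:\HH^\gamma\to B$ is flat and surjective \cite[\S 2]{BD}. The open substack $\MM$ of semistable Higgs bundles is a quotient stack with a good moduli space $M$, which is projective over $B$ (see \cite{F}, \cite{Si}, \cite{HL}). The fibres $\HH_b$, $\MM_b$, $M_b$ always carry their scheme structure.

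We shall need the bound $\dim M_b\le n$. By the $\C^*$-action and semicontinuity it suffices to take $b=0$. A point of $M_0$ comes from a stable nilpotent Higgs bundle for a Levi subgroup $L$. These form a stack of dimension at most $(g-1)\dim L$ \cite{Gi}, and their automorphism groups have dimension $\dim Z(L)\le \dim G-\dim L$. The bound follows.

\subsection{Cameral curves}\label{cameral}

The universal cameral curve $\pi:C\to\Sigma\times B$ is the pull-back of $\lie t\otimes K\to\lie c_K$. The evaluation map $\Sigma\times B\to\lie c_K$ is smooth, so $C$ is smooth. For any $b$, the bundle $\pi_*\OO_{C_b}$ is the sum of $\OO$ and negative powers of $K$, and so
\begin{equation}\label{const}
H^0(C_b,\OO)=\C .
\end{equation}
A root $\alpha$ defines a section of $\pi^*K$ which vanishes on the fixed locus of the reflection $s_\alpha$. The product of all the roots is the discriminant $D$, and $D(b)$ is a differential on $\Sigma$. Over a simple zero of $D(b)$ the curve $C_b$ is smooth and every Higgs field is regular. Let $B^0\subset B$ be the dense open set where all the zeros are simple.

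The regular centralizer is a smooth affine commutative group scheme $J$ on $\Sigma\times B$. Its local sections are the $W$-equivariant maps $u$ from $C$ to $T$ such that $\alpha(u)=1$ on the fixed locus of $s_\alpha$, for each root $\alpha$ (\cite{DG}, \cite[\S 2.4]{N}). Let $P\to B$ be the stack of $J$-torsors on $\Sigma$, with the group law written additively. It is smooth of relative dimension $n$. By (\ref{const}) each object has automorphism group $Z(G)$, so the isomorphism classes form a smooth algebraic space $|P|$ over $B$. We write $|P_b|^0$ for the identity component of a fibre, and $|P_b|^\tau$ for the elements which have a positive multiple in $|P_b|^0$.

Fix a square root of $K$. Twisting the Hitchin section by torsors identifies $P$ with the open substack of regular Higgs bundles. This is the locus where $h$ is smooth: the differentials of the basic invariants are independent only at regular elements. If $D(b)\neq 0$ then $P_b$ is dense in $\HH_b$, because the regular part of each affine Springer fibre is dense \cite[3.10.1, 4.16.1]{N}.

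A torsor $a\in P_b$ induces a $W$-equivariant $T$-bundle $\iota a$ on $C_b$, and hence a line bundle $a_\mu$ for each character $\mu$ of $T$. Conversely the homomorphism $u\mapsto\prod_w w\cdot u$ takes a $T$-bundle $A$ on $C_b$ to a $J$-torsor $\Nm A$, and
\begin{equation}\label{nmi}
\Nm \iota a=|W|a .
\end{equation}

\subsection{The dual fibration}

An invariant inner product identifies the Cartan subalgebras of $G$ and $\check G$, so the two groups have the same $B$, $B^0$ and $C$. We mark the objects belonging to $\check G$ with a check. Thus $y\in\check P_b$ gives a line bundle $y_\lambda$ on $C_b$ for each cocharacter $\lambda$ of $T$, and $w^*y_\lambda\cong y_{w^{-1}\lambda}$. Let $\mu_i$ and $\lambda_i$ be dual bases of characters and cocharacters of $T$. Write $d(F)=\det R\Gamma(C_b,F)$, and for two line bundles let
$$\langle N,N'\rangle=d(N\otimes N')\otimes d(N)^{-1}\otimes d(N')^{-1}\otimes d(\OO)$$
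be the Deligne pairing.

We use the generic duality theorem in the following form (\cite{DP}, \cite[\S 3]{CZ}). Over $B^0$ there is a line bundle $\LL$ on $P\times_B\check P$, multiplicative in each variable, which identifies $\check P$ with the stack of multiplicative line bundles on $P$. For $T$-bundles $A$ on $C_b$ it satisfies
\begin{equation}\label{aj}
\LL_{(\Nm A,\,y)}\cong\bigotimes_i\langle A_{\mu_i},y_{\lambda_i}\rangle .
\end{equation}
When $A=\lambda\otimes\OO(p)$ the right hand side is the fibre of $y_\lambda$ at $p$.

In concrete terms, for $b\in B^0$ the stack $\HH_b^\gamma$ is a $Z(G)$-gerbe over an abelian variety, and $y\mapsto\LL_y$ identifies $|\check P_b|$ with its group of degree zero line bundles. The automorphism group $Z(\check G)$ of $y$ acts on $\LL_y$ by a character, and each character occurs for exactly one $\gamma$.

For arbitrary $b$, we say that a line bundle on $\MM_b^\gamma$ has \emph{degree zero} if a positive power of it is pulled back from $\Pic^0(M_b^\gamma)$. Let $V\subset\check P$ be the open substack of stable regular $\check G$-Higgs bundles. Our result is the following.

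\begin{thm}\label{main}
The line bundle $\LL$ extends to $\HH\times_B\check P$, with $\LL_{y+y'}\cong\LL_y\otimes\LL_{y'}$. For every $b\in B$ and $\gamma\in\pi_1(G)$ it has the following properties.
\begin{enumerate}
\item[(i)] The map $y\mapsto\LL_y$ is an isomorphism from $|\check P_b|^\tau$ onto the group of degree zero line bundles on $\MM_b^\gamma$. It induces an isomorphism of algebraic groups $|\check P_b|^0\cong\Pic^0(M_b^\gamma)$.
\item[(ii)] If $y\ne0$ in $|\check P_b|$ then $H^*(\HH_b^\gamma,\LL_y)=0$. If moreover $y$ is a difference of two elements of $V_b$ then $H^*(\MM_b^\gamma,\LL_y)=0$. On both stacks $H^i(\OO)$ has dimension $\binom ni$.
\item[(iii)] The Fourier--Mukai functor with kernel $\LL$, from the derived category of quasi-coherent sheaves on $V$ to that on $\MM$, is fully faithful. The same is true for the fibres $V_b$ and $\MM_b$.
\end{enumerate}
\end{thm}

\section{The discriminant}
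\subsection{Codimension one}\label{codim}

Many of our identities will be checked over $B^0$ and then extended. For this we have to understand the fibres over a general point of any hypersurface in $B$.

Suppose that $G$ has no factor of type $A_1$. A level set in $\lie t$ of the quadratic invariants is then a product of quadrics in spaces of dimension at least two, and no component of such a quadric lies in a real hyperplane. Hence
\begin{itemize}
\item[$(*)$] $D$ does not vanish identically on any level set of the quadratic invariants.
\end{itemize}
It follows that \emph{the locus where $D(b)=0$ identically has codimension at least four in $B$}. Indeed for $g>2$ the values of $b$ at four general points can be prescribed independently. For $g=2$ this is true of the differentials of degree greater than $2$, and we apply $(*)$.

\begin{prp}\label{good}
There is an open set $B^1\supset B^0$, whose complement has codimension at least two, with the following property. For $b\in B^1$ there is an irreducible component $C'$ of $C_b$ on which each root vanishes at some point lying over a simple zero of $D(b)$.
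\end{prp}
\begin{prf}
The property is constructible, and it holds on $B^0$ since $\pi^*K$ has positive degree on $C'$. Suppose that it fails at the general point $b$ of an irreducible hypersurface $\Delta$. Then $D(b)$ is non-zero and has a multiple zero $x$.

Stratify the divisor $D=0$ in $\lie c_K$ by smooth subvarieties. As $b$ moves in $\Delta$, the point $x$ moves holomorphically and $b(x)$ stays in one stratum. Either this stratum has codimension at least two in $\lie c_K$, or the section $b$ is tangent to it. In both cases the tangent spaces to the stratum and to the section span a proper subspace. Differentiating $b(x)$ along $\Delta$, we therefore find a non-zero linear form $\xi$ on the fibre of $\lie c_K$ at $x$ such that
$$T_b\Delta=\{\dot b\in B:\ \xi(\dot b(x))=0\}.$$

Suppose that $g=2$ and that $\xi$ vanishes on the summands of degree greater than $2$. Then $\Delta$ is invariant under translation by the differentials of these degrees. The tangent hyperplane is unchanged by such translations, and it determines $x$ up to the hyperelliptic involution. So $D$ vanishes on a level set of the quadratic invariants, contrary to $(*)$. Thus in every genus $\xi$ is non-zero on a very ample summand $K^{d_i}$. It follows that $T_b\Delta$ determines $x$, which is therefore the only multiple zero.

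The point $x$ is not independent of $b$. If it were, $\Delta$ would consist of all $b$ with $b(x)$ in one component of $D=0$, and $\xi$ would be conormal to this component. Add to $b$ a section which vanishes at $x$ and whose derivative is not annihilated by $\xi$. This keeps $b$ in $\Delta$ and makes the zero simple, a contradiction.

Now take a component $C'$, and multiply together those roots which do not vanish on $C'$ over any simple zero. Suppose there are $k>0$ of them. The product is invariant under the stabilizer of $C'$, so it is a section of $K^k$ on $\Sigma$, and it vanishes only at $x$. Hence $K^k\cong\OO(k(2g-2)x)$. This holds for only finitely many $x$, which is a contradiction.
\end{prf}

\begin{prp}\label{integral}
Let $b\in B^1$. Then $C_b$ and each $\HH_b^\gamma$ are integral, and every Higgs bundle over $b$ is stable with automorphism group $Z(G)$. The same holds for $\check G$.
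\end{prp}
\begin{prf}
Each reflection fixes a smooth point of $C_b$ lying on $C'$, and so preserves $C'$. Thus $C_b$ is irreducible. It is Cohen--Macaulay and generically reduced, hence integral. An invariant reduction of a Higgs bundle to a proper parabolic subgroup would give a component of degree less than $|W|$, so every Higgs bundle is stable.

Away from the zeros of $D(b)$, an automorphism is an equivariant map from $C_b$ to $T$. The induced map to $T/W$ extends to $\Sigma$, so the automorphism is a constant $t\in T$. It is still a section of $J$ near each simple zero. Therefore $\alpha(t)=1$ for all roots, and $t\in Z(G)$.

A torus over a field of cohomological dimension one has trivial $H^1$. So every $J$-torsor is generically trivial, and the norm is surjective on sections over each punctured formal disc. Each element of $P_b$ is therefore the norm of a $T$-bundle on $C_b$, and these bundles are classified up to deformation by their degree, a cocharacter of $T$. Suppose $\alpha$ vanishes at a point $p$ over a simple zero, and let $z$ be a local coordinate there with $s_\alpha^*z=-z$. The bundle $\alpha^\vee\otimes\OO(p)$ has transition function $\alpha^\vee(z)$. Its norm $\alpha^\vee(-1)$ extends over $p$ as a section of $J$, so $\Nm(\alpha^\vee\otimes\OO(p))=0$. Hence $P_b$ has at most $|\pi_1(G)|$ components. Since $P_b$ is smooth and dense in the Cohen--Macaulay stack $\HH_b$, and no $\HH_b^\gamma$ is empty, each $\HH_b^\gamma$ is integral.
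\end{prf}

For an \'etale map $U\to B$, we write $U^0$ and $U^1$ for the inverse images of $B^0$ and $B^1$.

\begin{prp}\label{seesaw}
Let $Y$ be a connected component of the fibre product over $B$ of $U$ with any number of copies of $\HH$, $\MM$, $\check P$ and $C$. A line bundle on $Y$ which is trivial on each fibre over $U^0$ is pulled back from $U$. In particular it is trivial if $U=B$.
\end{prp}
\begin{prf}
The stack $Y$ is a local complete intersection, flat over $U$. Its fibres are smooth and proper over $U^0$ and integral over $U^1$, so $Y$ is normal. By the seesaw principle the line bundle is trivial over a dense open subset of $U$, and so is given by a divisor which does not dominate $U$. By flatness and integrality, each component of this divisor is the full inverse image of a divisor in $U$.
\end{prf}

\subsection{Extending sections}

The next result says that $|P|$ is a N\'eron model (compare \cite{Ki}). The local calculation is modelled on the description of $J$-torsors in \cite{DG}.

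\begin{prp}\label{neron}
If $U\to B$ is \'etale, then every section of $|P|$ over $U^0$ extends uniquely to $U$. The same holds for $|\check P|$.
\end{prp}
\begin{prf}
By Proposition \ref{integral}, over $B^1$ the space $M$ is non-singular and $\HH$ is a gerbe over it. By properness our section extends to a section of $M$ outside a closed set $S\subset U$ of codimension at least two, which we take to contain $U\setminus U^1$. The map $h$ is a submersion along a section, so this extension lies in $|P|$. It is unique since $M$ is separated.

By purity, gerbes and torsors for the finite group $Z(G)$ on $U\setminus S$ are trivial \'etale locally on $U$. So we may suppose that the section is given by a $J$-torsor $a$ on $\Sigma\times(U\setminus S)$, and any two choices are isomorphic locally on $U$. Since $J$ is affine, isomorphisms of torsors extend over sets of codimension two. This proves uniqueness. For existence, it remains to show that $a$ is trivial on the complement of $\Sigma\times S$ in the henselization of $\Sigma\times U$ at a closed point.

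Choose a component $Y$ of the cameral cover of this henselization. It is a regular local scheme, with closed point $o$. Its stabilizer $W_o$ is the Weyl group of the roots vanishing at $o$. Let $\alpha_i$ be simple roots for this system, $s_i$ the reflections, and $Y_i$ their smooth fixed divisors.

The $T$-bundle $\iota a$ extends to $Y$, so it has a trivialization $\sigma$. Write $\sigma=ue$, where $e$ is a local section of $a$ and $u$ is a local $T$-valued function on $Y$. Then
$$c_w=(w\cdot u)/u,\qquad v_i=\alpha_i(u)|_{Y_i}$$
do not depend on $e$. The cocycle $c$ extends to $Y$ by Hartogs' theorem. On $Y_i$ we have $c_{s_i}=\alpha_i^\vee(v_i)^{-1}$, so $v_i^2$, and hence $v_i$, is a unit on $Y_i$.

The $\alpha_i$ are independent, so after multiplying $\sigma$ by a constant we have $v_i(o)=1$ for all $i$. Then $c_w(o)=1$ for all $w\in W_o$. The maps $Y\to T$ with value $1$ at $o$ form a uniquely divisible group, on which $W_o$ has no $H^1$. Multiplying $\sigma$ by such a map, we can make $c=1$. Now $v_i^2=1$ and $v_i(o)=1$, so $v_i=1$. Every root vanishing at $o$ is conjugate under $W_o$ to some $\alpha_i$. Hence $u$ is a section of $J$, and $\sigma$ is a section of $a$.
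\end{prf}

\section{The Poincar\'e bundle}
\subsection{The extension}

A Poincar\'e bundle on singular fibres was constructed in \cite{Li}. The following argument gives it in the form that we need.

\begin{prp}
The line bundle $\LL$ extends, uniquely up to isomorphism, to $\HH\times_B\check P$. On $\HH\times_B\check P\times_B\check P$ we have $\LL_{y+y'}\cong\LL_y\otimes\LL_{y'}$.
\end{prp}
\begin{prf}
We claim that $\HH$ is non-singular outside codimension four. By Section \ref{codim} and flatness we may assume $D(b)\neq0$. By Serre duality, a singular point of $\HH$ has a non-zero infinitesimal automorphism. This gives a non-zero vector of $\lie t$ fixed by the stabilizer of a component of $C_b$, so $b$ comes from the Hitchin base of a maximal proper Levi subgroup $L$. That base has dimension $(g-1)\dim L+1$, so its image has codimension at least
$$(g-1)(\dim G-\dim L)-1\ge3 .$$
The regular Higgs bundles are non-singular points and are dense in $\HH_b$, which proves the claim.

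Now $\HH\times_B\check P$ is smooth over $\HH$. It is therefore a local complete intersection which is regular in codimension three, and so is locally factorial \cite[XI 3.14]{SGA}. Hence $\LL$ extends. The other statements follow from Proposition \ref{seesaw}.
\end{prf}

\subsection{A determinant formula}

From now on fibre products are taken in the derived sense, so that base change always holds. This makes no difference to products over $B$ of $\HH$, $\check P$ and $C$, which are flat.

Let $\tilde{\lie g}$ be the variety of pairs consisting of a Borel subalgebra and an element of it, and $\tilde{\lie g}\to\lie g\times_{\lie c}\lie t$ the Grothendieck resolution. Its source has trivial canonical bundle and its target is normal, so the derived direct image of $\OO$ is $\OO$. Its fibres are Springer fibres, which are connected and have no odd integral homology \cite{DLP}. Pulling back by the value $\Phi(x)$ of the Higgs field at a variable point $x\in\Sigma$, we obtain a proper map
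$$\psi:X'\to X=\HH\times_BC,\qquad R\psi_*\OO=\OO .$$
A point of $X'$ is a Higgs bundle, a point $x$, and a Borel subalgebra containing $\Phi(x)$.

A character $\mu$ of $T$ defines a line bundle on $X'$. Let $F_\mu$ be its derived direct image on $X$. This is a family of complexes on the cameral curves, and replaces the eigenspace bundle on a spectral curve. It is perfect over $\HH\times\Sigma$, because $X'$ is the derived zero locus of a section of a vector bundle on a flag bundle. So $d(F_\mu\otimes N)$ is defined for any line bundle $N$ on the cameral curve. Note that $F_\mu$ over an open subset of $\Sigma$ depends only on the Higgs bundle over that subset.

\begin{prp}\label{det}
Up to a line bundle pulled back from $\check P$,
$$\LL^{|W|}\cong\bigotimes_i d(F_{\mu_i}\otimes y_{\lambda_i})\otimes d(F_{\mu_i})^{-1}.$$
\end{prp}
\begin{prf}
Let $b\in B^0$ and $a\in P_b=\HH_b$. Then $F_\mu$ is the tensor product of $a_\mu$ with a line bundle independent of $a$. By (\ref{nmi}) and (\ref{aj}),
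$$\LL^{|W|}_{(a,y)}\cong\bigotimes_i\langle a_{\mu_i},y_{\lambda_i}\rangle .$$
The Deligne pairing is bimultiplicative. So the two sides of the proposition agree on $\HH_b\times\check P_b$ once each is divided by its restriction to the Hitchin section. Now apply Proposition \ref{seesaw}.
\end{prf}

\section{The Hecke correspondence}
\subsection{The construction}

We use the correspondence attached to an affine simple reflection, as in \cite{Y} and \cite{BR}. Let $\theta$ be the highest root of one simple factor of $G$. In the loop group at $x$, let $\mathbf I$ be the Iwahori subgroup and $\mathbf P\supset\mathbf I$ the minimal parahoric subgroup for the affine simple root of that factor. The reductive quotient of $\mathbf P$ has Lie algebra $\lie m$, with Cartan subalgebra $\lie t$ and roots $\pm\theta$.

Let $\HH_{\mathbf P}$ be the derived stack which classifies a point $x$, a $G$-bundle with parahoric structure $\mathbf P$ at $x$, and a section of its adjoint bundle tensored with $K$. The invariant polynomials have no poles on $\Lie\mathbf P$, so $\HH_{\mathbf P}$ maps to $\Sigma\times B$. The same definition with $\mathbf I$ in place of $\mathbf P$ gives $X'$. Now $\Lie\mathbf I$ is the inverse image in $\Lie\mathbf P$ of a Borel subalgebra of $\lie m$. Therefore $X'\to\HH_{\mathbf P}$ is the pull-back of $\tilde{\lie m}\to\lie m$ by the image of the Higgs field in $\lie m$.

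Let $\Gamma\subset\tilde{\lie m}\times\tilde{\lie m}$ be the closure of the set of pairs consisting of one element of $\lie m$ and two distinct Borel subalgebras containing it. Each projection $\Gamma\to\tilde{\lie m}$ is the blow-up of the smooth codimension two locus where the element is central. The two maps $\Gamma\to\lie t$ differ by $s_\theta$. Pulling $\Gamma$ back to $\HH_{\mathbf P}$ gives a derived stack $Z$ with two maps $r_1,r_2:Z\to X'$. Put
$$p_1=\psi r_1,\qquad p_2=s_\theta\psi r_2,$$
where $s_\theta$ acts on the factor $C$ of $X$. Then $p_1,p_2:Z\to X$ are proper, they induce the same map $Z\to C$, and
\begin{equation}\label{push}
Rp_{1*}\OO_Z=Rp_{2*}\OO_Z=\OO_X .
\end{equation}
The two Higgs bundles defined by a point of $Z$ are identified away from $x$.

Over $B^0$ the Higgs fields are regular and the affine Springer fibres are discrete, so $\psi$, $r_1$ and $r_2$ are isomorphisms. Where $\Phi(x)$ is regular semisimple, $p_2p_1^{-1}$ modifies the bundle at $x$ by the translation part $\pm\theta^\vee$ of the affine reflection. So for $b\in B^0$ it is the automorphism
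\begin{equation}\label{transl}
(a,p)\mapsto(a\pm\Nm(\theta^\vee\otimes\OO(p)),\,p)
\end{equation}
of $P_b\times C_b$, first on a dense open set and then everywhere by separatedness. The sign depends on conventions and plays no role. Since $\theta^\vee$ is zero in $\pi_1(G)$, the correspondence preserves each $\gamma$.

\subsection{The eigenvalue}

\begin{prp}\label{eigen}
On $Z\times_B\check P$ we have $p_2^*\LL\cong p_1^*\LL\otimes y_{\theta^\vee}^{\pm1}$, where the last factor is pulled back from $C\times_B\check P$.
\end{prp}
\begin{prf}
Put $\mathcal D=p_2^*\LL\otimes p_1^*\LL^{-1}$. We cannot apply Proposition \ref{seesaw} on $Z$, so we first show that $\mathcal D$ descends to $X\times_B\check P$.

Let $N=y_{\lambda_i}$. Locally on $\Sigma\times\check P$ we can write $N=\OO(D_1-D_2)$, where $D_1$ and $D_2$ are relative effective Cartier divisors on the cameral curve which miss the fibre over $x$. To do so, take for $D_2$ a large multiple of another fibre, and choose a section of $N(D_2)$ with no zeros over $x$. Then
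$$d(F_\mu\otimes N)\otimes d(F_\mu)^{-1}\cong d(F_\mu\otimes N|_{D_1})\otimes d(F_\mu\otimes\OO_{D_2})^{-1},$$
and the right hand side depends only on the Higgs bundle away from $x$. By Proposition \ref{det}, $\mathcal D^{|W|}$ is trivial locally on $\Sigma\times\check P$.

So $\mathcal D$ is locally associated to a torsor under the $|W|$-th roots of unity. The fibres of $r_1$ are points or projective lines, and those of $\psi$ are Springer fibres. All are connected and have no $H^1$ with finite coefficients. By proper base change the torsor, and hence $\mathcal D$, is trivial locally on $X\times_B\check P$. By (\ref{push}), $\mathcal D_0=Rp_{1*}\mathcal D$ is then a line bundle and $\mathcal D\cong p_1^*\mathcal D_0$.

On each fibre over $B^0$, (\ref{transl}) and (\ref{aj}) show that $\mathcal D_0\cong y_{\theta^\vee}^{\pm1}$. By Proposition \ref{seesaw} this holds on all of $X\times_B\check P$.
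\end{prf}

\begin{prp}\label{torsion}
Let $b\in B$ and $y\in\check P_b$, and suppose that $H^*(\HH_b^\gamma,\LL_y)\neq0$. Then $y_\lambda$ is trivial on $C_b$ for every $\lambda$ in the coroot lattice of $G$. Consequently $ky=0$ in $|\check P_b|$, where $k=|W|\,|\pi_1(G)|$.
\end{prp}
\begin{prf}
Put $H=R\Gamma(\HH_b^\gamma,\LL_y)$ and $\Lambda=y_{\theta^\vee}^{\pm1}$. Let $N$ be a perfect complex on $C_b$. Pull back $\LL_y\boxtimes N$ by $p_2$ to the derived fibre $Z_b$, and calculate its cohomology by pushing down along $p_2$ and along $p_1$. By (\ref{push}) and Proposition \ref{eigen} we get an isomorphism
$$H\otimes R\Gamma(C_b,N)\cong H\otimes R\Gamma(C_b,N\otimes\Lambda),$$
natural in $N$. Let $H^i$ be the first non-zero cohomology group of $H$; it need not be finite-dimensional. If $N$ is a sheaf, we obtain in degree $i$
$$H^i\otimes H^0(C_b,N)\cong H^i\otimes H^0(C_b,N\otimes\Lambda).$$

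Apply this to a line bundle $N$ and to its restriction to a fibre $\pi^{-1}(x)$. By naturality the two isomorphisms commute with restriction, and the second is linear over the functions on $\pi^{-1}(x)$. It follows that $N$ is generated by global sections if and only if $N\otimes\Lambda$ is. Taking $N=\OO$ and $N=\Lambda^{-1}$, we see that $\Lambda$ and $\Lambda^{-1}$ are both globally generated. By (\ref{const}) they have sections whose product is a non-zero constant, so $\Lambda$ is trivial.

By equivariance each $y_{w\theta^\vee}$ is trivial, and as the simple factor varies the $w\theta^\vee$ generate the coroot lattice. This lattice has index $|\pi_1(G)|$, so $|\pi_1(G)|\,\iota y$ is trivial. The last statement follows from (\ref{nmi}).
\end{prf}

\section{Stability}

The correspondence does not preserve semistability, so we must compare cohomology on $\HH_b$ and on $\MM_b$.

\subsection{Weights}

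Let $\lambda\neq0$ be a dominant cocharacter of $T$, with centralizer $L\subset G$ and stabilizer $W_L\subset W$. Let $2\rho$ be the sum of the positive roots, and put
$$\eta_\lambda=(2g-2)\langle2\rho,\lambda\rangle .$$
Suppose that $b$ lifts to a section $b_L$ of $(\lie t/W_L)_K$. The cameral curve of $b_L$ is a subcurve $C_L\subset C_b$ of degree $|W_L|$. For $y\in\check P_b$ define
$$\nu(y)=\frac1{|W_L|}\deg(y_\lambda|_{C_L}).$$
This is additive in $y$, and it vanishes on $|\check P_b|^\tau$. It has one meaning for $G$ and another for $\check G$.

\begin{prp}\label{weight}
(a) If a Higgs bundle is induced from an $L$-Higgs bundle with invariants $b_L$, then the one-parameter group $\lambda$ of its automorphisms acts on the fibre of $\LL_y$ with weight $\pm\nu(y)$.

(b) The regular $\check G$-Higgs bundle $y$ is stable if and only if $|\nu(y)|<\eta_\lambda/2$ for all $\lambda$ and $b_L$.
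\end{prp}
\begin{prf}
(a) Let $F_\mu^j$ be the summand of $F_\mu$ of weight $j$. Up to the overall sign of the weights, we claim that its cycle on $C_b$ is
$$[F_\mu^j]=\sum_{w\in W_L\backslash W,\ \langle w\mu,\lambda\rangle=j}[w^{-1}C_L].$$
Both sides are pulled back from perfect complexes on $\Lie L$ with an action of $\C[\lie t]$. A zero-cycle in $\lie t$ is determined by the traces of the elements of $\C[\lie t]$, and these traces are regular functions on $\Lie L$. So it suffices to compare them at a regular element $t\in\lie t$. There the Borel subalgebra indexed by $w$ lies over $w^{-1}t$ and contributes a line of weight $\langle w\mu,\lambda\rangle$. This proves the claim.

By Riemann--Roch, the weight of $d(F_\mu\otimes N)\otimes d(F_\mu)^{-1}$ is the degree of $N$ on $\sum_j j[F_\mu^j]$. Since $\sum_i\langle w\mu_i,\lambda\rangle\lambda_i=w^{-1}\lambda$, Proposition \ref{det} shows that $\LL_y^{|W|}$ has weight
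$$\sum_{w\in W_L\backslash W}\deg(y_{w^{-1}\lambda}|_{w^{-1}C_L})=|W|\,\nu(y).$$

(b) Regard $\lambda$ as a dominant character of the standard parabolic subgroup $Q_+\subset\check G$ with Levi factor $\check L$, and let $Q_-$ be the opposite parabolic. The parabolic subalgebras of a given one of these types which contain a regular element correspond to the lifts of its invariants to $\lie t/W_L$. So $b_L$ determines invariant reductions of $y$ to $Q_+$ and $Q_-$, and every invariant parabolic reduction arises in this way. Let $d_\pm(y)$ be the degrees of the line bundles on $\Sigma$ associated to these reductions by $\lambda$. Stability means that $d_+(y)<0<d_-(y)$ for all $\lambda$ and $b_L$.

The group $\check J$ acts on both line bundles through $\lambda$, evaluated on $C_L$. Hence $d_\pm(y)=d_\pm(0)+\nu(y)$.

It remains to find $d_\pm(0)$. The Hitchin section has a Borel reduction whose $\check T$-bundle is $K^\rho$. Relative to this reduction the Higgs field has non-zero components along all the negative simple roots, and none along the other negative roots. By the Bruhat decomposition, any Borel subalgebra containing such an element is opposite to the given one. So the invariant reductions are everywhere transverse to the Borel reduction, and the two line bundles are $K^{\mp\langle\rho,\lambda\rangle}$. Thus $d_\pm(0)=\mp\eta_\lambda/2$.
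\end{prf}

\begin{rmk}
Stability for $\check G$ thus corresponds to a bound on weights for $G$. This is the pattern predicted in \cite{PT}.
\end{rmk}

\subsection{Restriction to the semistable locus}

Let $\Omega\subset\check P$ be the image of the difference map $V\times_BV\to\check P$. It is open, since this map is smooth. By Proposition \ref{weight}(b), both $V$ and $\Omega$ contain every $|\check P_b|^\tau$, and $|\nu(y)|<\eta_\lambda$ for $y\in\Omega$.

We now use the quantization theorem of Halpern-Leistner (\cite[Proposition 2.2]{HL}, based on \cite{HL0}). The centre of an unstable Harder--Narasimhan stratum of $\HH$ consists of semistable $L$-Higgs bundles, where $L$ is the centralizer of a dominant cocharacter $\lambda$. Let $\eta$ be the weight there of the determinant of the positive weight part of the cotangent complex of $\HH$. The theorem says that a perfect complex whose weights on each centre are less than the corresponding $\eta$ has the same cohomology on $\HH$ and on $\MM$.

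\begin{prp}\label{quant}
If $y\in\Omega_b$ then $H^*(\HH_b^\gamma,\LL_y)\cong H^*(\MM_b^\gamma,\LL_y)$.
\end{prp}
\begin{prf}
The tangent complex of $\HH$ is $R\Gamma(\Sigma,\ad E\to\ad E\otimes K)[1]$. By Riemann--Roch, its summand of weight $j$ has rank $2g-2$ times the multiplicity of $j$ in $\lie g$. Hence $\eta=\eta_\lambda$. Since $h$ is flat, $\HH_b\subset\HH$ is a regular embedding, and the direct image of $\LL_y$ is a perfect complex on $\HH$. Its weights on a centre are those of $\LL_y$. By Proposition \ref{weight} they are less than $\eta_\lambda$.
\end{prf}

\section{Duality}

We now prove Theorem \ref{main}, beginning with part (ii).

\subsection{Cohomology}

Let $p:\MM\times_B\Omega\to\Omega$ be the projection and $e:B\to\Omega$ the zero section.

\begin{prp}\label{direct}
$Rp_*\LL\cong e_*\OO_B[-n]$. The contribution of $\MM^\gamma$ is the summand on which $Z(\check G)$ acts by the character corresponding to $\gamma$.
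\end{prp}
\begin{prf}
Let $\mathcal K$ be the contribution of $\MM^\gamma$. Since $\MM^\gamma$ is flat over $B$ and $M^\gamma$ is projective over $B$, the complex $\mathcal K$ is perfect and commutes with base change. Direct image from $\MM_b$ to $M_b$ is exact and $\dim M_b\le n$. So $\mathcal K$ is locally a complex of vector bundles in degrees $0,\dots,n$.

Let $S\subset|\Omega|$ be its support, with the reduced structure. By Propositions \ref{quant} and \ref{torsion}, for $\lambda$ in the coroot lattice $y_\lambda$ is trivial at each point $y\in S$. By (\ref{const}) and the seesaw principle it is trivial locally on $S$. So $S$ maps, as an algebraic space, into the kernel of multiplication by $k$ on $|\check P|$. Multiplication by $k$ is \'etale, so this kernel is \'etale over $B$. Thus $S$ is unramified over $B$, and has codimension at least $n$ in the smooth $2n$-dimensional space $|\Omega|$.

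We now argue as in \cite{A1}. By the acyclicity lemma, $\mathcal K$ has cohomology only in degree $n$. The cohomology sheaf has projective dimension at most $n$, so it is Cohen--Macaulay of pure codimension $n$. Hence $S$ has pure dimension $n$ and is \'etale over $B$.

Over $B^0$, Mumford's calculation \cite[\S13]{Mu} shows that the sheaf is a line bundle on the zero section. Apply the uniqueness in Proposition \ref{neron} to the tautological section of $|\check P|$ over $S$. It shows that $S$ is the zero section over all of $B$. The sheaf has no embedded points, so it is annihilated by the ideal of $S$. It is therefore a maximal Cohen--Macaulay module of rank one on $B$, that is, a trivial line bundle. The action of $Z(\check G)$ can be read off over $B^0$. Summing over $\gamma$ gives the regular representation, which is $e_*\OO_B$.
\end{prf}

Taking fibres, we see that $\LL_y$ has no cohomology on $\MM_b^\gamma$ when $y\in\Omega_b$ is non-zero. At $y=0$ the Koszul complex of the zero section gives $\dim H^i(\MM_b^\gamma,\OO)=\binom ni$. By Proposition \ref{quant} both statements hold on $\HH_b^\gamma$ too. If $y\notin\Omega_b$ then $y$ has infinite order, and $H^*(\HH_b^\gamma,\LL_y)=0$ by Proposition \ref{torsion}. This proves part (ii).

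\subsection{The dual variety}

The automorphism group of a closed point of $\MM_b^\gamma$ acts on $\LL_y$ by a character which is locally constant in $y$. It is therefore trivial on the identity component, and there the family $\LL_y$ descends to $M_b^\gamma$ \cite[Theorem 10.3]{Al}. We obtain a homomorphism of algebraic groups
$$|\check P_b|^0\to\Pic^0(M_b^\gamma).$$
In particular $\LL_y$ has degree zero for $y\in|\check P_b|^\tau$. If such an $\LL_y$ is trivial then it has a section, and $y=0$ by part (ii). So $y\mapsto\LL_y$ is injective on $|\check P_b|^\tau$. Since $\dim H^1(M_b^\gamma,\OO)=n$, the displayed map is an injection between connected complex algebraic groups of the same dimension. It is therefore an isomorphism.

It remains to show that every degree zero line bundle $N$ on $\MM_b^\gamma$ occurs. Since $\Pic^0$ is divisible we may suppose that $N$ has finite order, and so comes from a torsor under a finite cyclic group. This torsor extends uniquely to every infinitesimal neighbourhood of $\MM_b^\gamma$. Grothendieck's existence theorem holds for quotient stacks with projective good moduli spaces \cite[\S4.2]{HLP}, so the torsor extends over the completion of $B$ at $b$. By Artin approximation, $N$ extends to a line bundle of finite order on $\MM^\gamma\times_BU$, where $U$ is a connected \'etale neighbourhood of $b$.

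By generic duality this line bundle defines a section $y$ of $|\check P|$ over $U^0$, of finite order. By Proposition \ref{neron} the section extends to $U$ and still has finite order. After refining $U$ we may lift it to $\check P$. Then $N\otimes\LL_y^{-1}$ is trivial on each fibre over $U^0$, so by Proposition \ref{seesaw} it is pulled back from $U$. Hence $N\cong\LL_{y(b)}$ on $\MM_b^\gamma$. This proves part (i).

\subsection{The Fourier--Mukai transform}

Write $\mathbf D(Y)$ for the derived category of quasi-coherent sheaves on $Y$. For the quotient stacks considered here it is generated by perfect complexes, and
$$\mathbf D(\MM\times_BY)=\mathbf D(\MM)\otimes_{\mathbf D(B)}\mathbf D(Y)$$
by \cite{BFN}. Direct image along $h:\MM\to B$ preserves perfect complexes. So $h^*$ has a $\mathbf D(B)$-linear left adjoint $h_+$, given on perfect complexes by $h_+F=(Rh_*F^\vee)^\vee$. Tensoring with $\mathbf D(Y)$ gives a left adjoint $p_+$ to pull-back along $p:\MM\times_BY\to Y$. It commutes with tensor products, pull-backs and direct images in the variable $Y$.

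Let $p$ and $p'$ be the projections of $\MM\times_BV$ to $V$ and $\MM$. Our functor and its left adjoint are
$$\mathcal F(A)=Rp'_*(\LL\otimes p^*A),\qquad \mathcal G(F)=p_+(\LL^{-1}\otimes p'^*F).$$
So $\mathcal G\mathcal F$ is the integral transform whose kernel on $V\times_BV$ is the dual of the direct image of $\LL_{y'-y}$. By Proposition \ref{direct} and base change along the difference map, this direct image is $\delta_*\OO_V[-n]$, where $\delta$ is the diagonal. By duality its dual is $\delta_*\det T_{V/B}$. The relative tangent bundle of a group is pulled back from $B$, so this determinant is trivial.

Thus $\mathcal G\mathcal F$ is isomorphic to the identity. It follows formally that the counit of the adjunction is an isomorphism, so $\mathcal F$ is fully faithful. Proposition \ref{direct} is compatible with restriction to the fibre over $b$, so the same argument applies there. This completes the proof of Theorem \ref{main}. \hfill$\Box$

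\section{The groups $G_2$ and $Sp(2m)$}

We end by returning to the groups considered in \cite{H}.

\subsection{The group $G_2$}

Here the centre and the fundamental group are trivial, and there is no restriction on the genus $g>1$. Let $\pm x_1,\pm x_2,\pm x_3$, with $x_1+x_2+x_3=0$, be the non-zero weights of the seven-dimensional representation. The basic invariants are $f=x_1^2+x_2^2+x_3^2$ and $q=(x_1x_2x_3)^2$. When $\check G$ is identified with $G$, the identification of Cartan subalgebras can be taken to be a rotation through a right angle. As in \cite{H}, this fixes $f$ and sends $q$ to
$$q^\vee=\frac1{27}\prod_{i<j}(x_i-x_j)^2=\frac1{54}f^3-q .$$
So $\check P_{(f,q)}=P_{(f,q^\vee)}$, and Theorem \ref{main} gives the following.

\begin{thm}
For all $(f,q)\in H^0(\Sigma,K^2)\oplus H^0(\Sigma,K^6)$,
$$\Pic^0(M_{(f,q)})\cong P^0_{(f,q^\vee)},$$
and the group of degree zero line bundles on $\MM_{(f,q)}$ is $P^\tau_{(f,q^\vee)}$. The non-trivial ones have no cohomology. The derived category of the stable regular $G_2$-Higgs bundles over $(f,q^\vee)$ embeds fully faithfully in that of $\MM_{(f,q)}$.
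\end{thm}

\begin{ex}
At $f=q=0$ the regular centralizer is the additive group of $K^{-1}\oplus K^{-5}$. So the degree zero line bundles on the semistable nilpotent cone form the vector space
$$H^1(\Sigma,K^{-1})\oplus H^1(\Sigma,K^{-5})$$
of dimension $14(g-1)$.
\end{ex}

\subsection{The groups $Sp(2m)$ and $SO(2m+1)$}

Let $S$ be any spectral curve $x^{2m}+a_2x^{2m-2}+\dots+a_{2m}=0$, and $\bar S$ its quotient by $x\mapsto-x$. The regular centralizer for $Sp(2m)$ is the kernel of the norm $\OO_S^*\to\OO_{\bar S}^*$, and for $SO(2m+1)$ it is $\OO_S^*/\OO_{\bar S}^*$. Suppose $(g,m)\neq(2,1)$. Then Theorem \ref{main} identifies $\Pic^0$ of the $Sp(2m)$ fibre with the identity component of $\Pic(S)/\Pic(\bar S)$. For either topological type, it identifies $\Pic^0$ of the $SO(2m+1)$ fibre with the identity component of the kernel of $\Nm:\Pic(S)\to\Pic(\bar S)$. When $S$ is smooth these are the Prym variety's dual and the Prym variety found in \cite{H}. We now see that the same two descriptions hold for every $S$.

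\end{document}
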